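\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{indentfirst}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newcommand{\lb}{\lambda}
\newcommand{\row}{\operatorname{row}}
\newcommand{\col}{\operatorname{col}}

\begin{document}

\begin{center}
{\bf \Large Extremal Functions of Forbidden Matrices at Every Level \\[4pt] of the Inverse Ackermann Hierarchy}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{.2in}

\begin{abstract}
Let $f(n,P,d)$ be the largest number of ones in a $d$-dimensional zero-one matrix of side $n$ that avoids the pattern $P$. Permutation matrices, and the tuple permutation matrices obtained by repeating their entries in one direction, have extremal function $O(n^{d-1})$. Few orders of growth just above this one are known. In two dimensions, no pattern was known to have an order strictly between the Davenport--Schinzel range $n2^{\alpha(n)^{O(1)}}$ and $n\log n/\log\log n$. Pettie and Tardos asked whether $n\log\log n$, or other functions in this gap, can arise from a single pattern.

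We show that the gap contains infinitely many orders of growth. Doubling one row and one column of a permutation matrix can give extremal function $\Theta(n\log\log n)$, $\Theta(n\log^*n)$, $\Theta(n\log^{**}n)$, and so on through every level of the inverse Ackermann hierarchy. Our patterns form an explicit family indexed by words in two letters, and we determine the order of the extremal function of every member. The same factors occur over $n^{d-1}$ in every dimension $d\ge2$.
\end{abstract}

\section{Introduction}

Forbidden submatrices entered combinatorics through problems in discrete and computational geometry \cite{BG,F}. They later led to the proof of the Stanley--Wilf conjecture \cite{MT} and to the theory of twin-width \cite{BKTW,GM}. The guiding problem of the subject, due to F\"uredi and Hajnal \cite{FH}, is to classify patterns by their extremal functions. This paper concerns a basic part of that problem: which orders of growth occur at all?

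A $d$-dimensional $0$-$1$ matrix $A$ contains a pattern $P$ if some submatrix of $A$ has a one wherever $P$ does, and it avoids $P$ otherwise. We write $|A|$ for the number of ones in $A$, and $f(n,P,d)$ for the maximum of $|A|$ over all $n\times\cdots\times n$ matrices that avoid $P$. Logarithms are binary.

Orders of growth pass from two dimensions to higher ones. For a two-dimensional $P$, let $P^{(d)}$ be the $d$-dimensional matrix with a one at $(i,j,j,\ldots,j)$ for each one $(i,j)$ of $P$.

\begin{pro}\label{dim}
If $P$ has no zero column and $d\ge2$, then
\[
n^{d-2}f(n,P,2)\le f(n,P^{(d)},d)\le(2n-1)^{d-2}f(n,P,2).
\]
\end{pro}
\begin{proof}
If $A$ avoids $P$, then the matrix whose entry at $(i_1,\ldots,i_d)$ is $a_{i_1,i_2}$ avoids $P^{(d)}$. Conversely, a matrix that avoids $P^{(d)}$ is the union of $(2n-1)^{d-2}$ slices $\{(i,j,j+s_3,\ldots,j+s_d)\}$. Each slice, read as a matrix in $i$ and $j$, avoids $P$.
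\end{proof}

The best understood patterns come from permutations. Marcus and Tardos \cite{MT} proved that $f(n,P,2)=O(n)$ for permutation matrices. Geneson \cite{G} proved the same for tuple permutation matrices, in which all rows, or else all columns, are repeated. Klazar and Marcus \cite{KM} and Geneson and Tian \cite{GT} obtained the corresponding bounds $O(n^{d-1})$ in higher dimensions. The repetitions must all be in one direction. Keszegh \cite{K} found patterns $H_0,H_1,\ldots$, each a permutation matrix with one doubled row and one doubled column, whose extremal functions are $\Theta(n\log n)$; see also \cite{G,P}.

Just above the linear patterns lie the quasilinear ones, with $f(n,P,2)\le n2^{\alpha(n)^{O(1)}}$, where $\alpha$ is the inverse Ackermann function. They are tied to Davenport--Schinzel sequences \cite{FH,HS,K}. For a long time no pattern was known between this range and $n\log n$. Tardos \cite{T} obtained the orders $n\log n/\log\log n$ and $n\log\log n$ by forbidding two patterns at once. Pettie and Tardos \cite{PT1,PT2} asked whether these, or other functions in the gap, can be realized by a single pattern. Geneson and Pettie \cite{GP} recently realized $n\log n/\log\log n$. To our knowledge, this was the smallest known order of growth for a pattern that is not quasilinear.

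In this paper we realize $n\log\log n$ and infinitely many smaller orders. For positive integers $x$, let $\lb_1(x)=\lceil\log x\rceil$, and let $\lb_{k+1}(x)$ be the number of times $\lb_k$ must be applied to bring $x$ down to $1$. Thus $\lb_2=\log^*$ and $\lb_3=\log^{**}$. Each $\lb_k$ grows faster than every function $2^{\alpha(n)^{O(1)}}$. We associate a pattern $P_w$ to each word $w$ over $\{+,-\}$. Let $r$ be the largest number of disjoint factors $+-$ or $-+$ in $w$. Theorem \ref{main} shows that
\[
f(n,P_w,2)=
\begin{cases}
\Theta(n\log n)&\text{if } r=0,\\
\Theta(n\log\log n)&\text{if } r=1,\\
\Theta(n\lb_k(n))&\text{if } r\in\{2k-2,\,2k-1\}\text{ and } k\ge2.
\end{cases}
\]
Keszegh's patterns belong to the case $r=0$, and every $P_w$ is a permutation matrix with one doubled row and one doubled column. So the smallest departure from tuple permutation matrices already produces the whole hierarchy. The same sequence of functions describes the space needed to answer range product queries in $r+2$ steps \cite{AS}, although we know of no reduction between the two problems.

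The lower bounds come from iterated replacement products of ordered graphs, with a double recursion in the spirit of Hart and Sharir \cite{HS}. The upper bounds are the harder part. We sort the ones of a matrix into a few levels by adapting the greedy merging of Guillemot and Marx \cite{GM} and of twin-width \cite{BKTW}. Nearby columns that meet many levels can then be grouped into bundles. Contracting the bundles gives a much smaller matrix, which avoids certain copies of $P_{w'}$ for a shorter word $w'$. A bound for $w'$ therefore allows us to use fewer levels for $w$.

Section \ref{patterns} defines the patterns and states the main theorem. Section \ref{lower} proves the lower bounds, and Section \ref{upper} proves the upper bounds. Section \ref{conclusion} lists some open problems.

\section{Chain matrices}\label{patterns}

Two ones form a \emph{vertical pair} if they share a column and a \emph{horizontal pair} if they share a row. Any other two ones have a \emph{sign}, which is $+$ if the lower one is farther right and $-$ otherwise.

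Let $w=w_1\cdots w_q$ be a word over $\{+,-\}$, possibly empty. The \emph{chain matrix} $P_w$ has side $3q+4$. It consists of single ones $z_0,\ldots,z_q$ and pairs $M_0,\ldots,M_{q+1}$. The pair $M_0$ is vertical, the pair $M_{q+1}$ is horizontal, and $M_i$ has sign $w_i$ for $1\le i\le q$. These objects occupy disjoint intervals of rows and disjoint intervals of columns, in the following orders:
\begin{align}
\text{top to bottom:}\quad& z_0,\ M_0,\ z_1,\ M_1,\ \ldots,\ z_q,\ M_q,\ M_{q+1};\label{roworder}\\
\text{left to right:}\quad& M_0,\ M_1,\ z_0,\ M_2,\ z_1,\ \ldots,\ M_{q+1},\ z_q.\label{colorder}
\end{align}
For example, with dots in place of zeros,
\[
P_{+-}=\left(\begin{smallmatrix}
\cdot&\cdot&\cdot&1&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
1&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
1&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&1&\cdot&\cdot&\cdot\\
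\cdot&1&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&\cdot&1&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&1\\
\cdot&\cdot&\cdot&\cdot&\cdot&1&\cdot&\cdot&\cdot&\cdot\\
\cdot&\cdot&\cdot&\cdot&1&\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&1&1&\cdot
\end{smallmatrix}\right).
\]
The matrix $P_w$ arises from a permutation matrix of side $3q+3$ by doubling one row and one column. If all letters of $w$ are $-$, it is the transpose of Keszegh's $H_q$.

A \emph{factor} of $w$ is a possibly empty block of consecutive letters. The \emph{rank} of $w$ is the largest number of disjoint factors equal to $+-$ or $-+$.

\begin{theo}\label{main}
Let $w$ have rank $r$ and let $d\ge2$. If $r=1$, then $f(n,P_w^{(d)},d)=\Theta(n^{d-1}\log\log n)$. Otherwise,
\[
f(n,P_w^{(d)},d)=\Theta\bigl(n^{d-1}\lb_{\lfloor r/2\rfloor+1}(n)\bigr).
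\]
\end{theo}

By Proposition \ref{dim}, it suffices to treat $d=2$, which is done in Theorems \ref{lowerbound} and \ref{upperbound}. The matrix displayed above has extremal function $\Theta(n\log\log n)$. An alternating word of length $4k-4$ gives a matrix of side $12k-8$, with $12k-7$ ones, whose extremal function is $\Theta(n\lb_k(n))$.

Both proofs rest on a self-similarity of chain matrices. For $1\le i,j\le q$, the \emph{$i$-head} of $P_w$ consists of $z_0,M_0,\ldots,z_{i-1},M_{i-1}$, and the \emph{$j$-tail} consists of $z_j,M_{j+1},\ldots,z_q,M_{q+1}$. Suppose $i<j$. If we delete the $i$-head and the $j$-tail, squeeze $M_i$ into one column, and squeeze $M_j$ into one row, we obtain $P_{w_{i+1}\cdots w_{j-1}}$.

There is also a symmetry. The reflection that exchanges the top and right sides of a matrix preserves signs. It takes $P_w$ to the chain matrix of the reversed word, which has the same rank, and it exchanges heads and tails. Every appeal to symmetry below refers to this reflection.

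Finally, we record some facts about $\lb_k$. By induction, $\lb_k$ is nondecreasing and unbounded, $\lb_k(x)<x$, and $\lb_{k+1}(x)=1+\lb_{k+1}(\lb_k(x))\le\lb_k(x)$ for $x\ge2$. It follows that $\lb_k(2^x)\le1+\lb_k(x)$ for $k\ge2$. Hence, for all $k\ge1$ and each fixed positive integer $c$,
\begin{equation}\label{lambda}
\lb_k(2^x)\le2^{\lb_k(x)}\qquad\text{and}\qquad\lb_k(x^c)=O(\lb_k(x)).
\end{equation}

\section{Lower bounds}\label{lower}

In this section we construct dense matrices that avoid $P_w$.

\begin{theo}\label{lowerbound}
Let $w$ have rank $r$. Then $f(n,P_w,2)$ is $\Omega(n\log n)$ if $r=0$, is $\Omega(n\log\log n)$ if $r=1$, and is $\Omega(n\lb_k(n))$ if $k\ge2$ and $r\le2k-1$.
\end{theo}

We work with simple graphs on linearly ordered vertex sets. An edge $xy$ with $x<y$ has \emph{left end} $x$ and \emph{right end} $y$. The matrix of such a graph has a one in row $y$ and column $x$ for each edge $xy$ with $x<y$. The sign of two edges is the sign of the corresponding ones.

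For a word $u=u_1\cdots u_p$, a \emph{$u$-chain} is a sequence $M_0,\ldots,M_{p+1}$ of two-element sets of edges such that:
\begin{enumerate}
\item the edges of $M_0$ share their left end, the edges of $M_{p+1}$ share their right end, and $M_l$ has sign $u_l$ for $1\le l\le p$;
\item if $xy\in M_l$ and $x'y'\in M_{l+1}$, then $x\le x'\le y\le y'$.
\end{enumerate}
A graph is \emph{$w$-free} if it has no $u$-chain for any factor $u$ of $w$.

\begin{lem}\label{tomatrix}
If an ordered graph has no $w$-chain, then its matrix avoids $P_w$.
\end{lem}
\begin{proof}
We show that the pairs in a copy of $P_w$ form a $w$-chain. Only the inequality $x'\le y$ needs checking. The one $z_l$ lies to the right of $M_{l+1}$ and above $M_l$. If it corresponds to the edge $x''y''$, then $x'<x''<y''<y$.
\end{proof}

Suppose that the vertex set of a graph is split into intervals, called \emph{blocks}. An edge between different blocks is a \emph{link}.

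\begin{lem}\label{blocks}
Suppose that the links form a matching and that no block contains a $u$-chain. For every $u$-chain $M_0,\ldots,M_{p+1}$ there are indices $1\le i\le j\le p$ such that $M_i,\ldots,M_j$ consist of links, $M_i$ is the only one of these pairs whose left ends share a block, and $M_j$ is the only one whose right ends share a block.
\end{lem}
\begin{proof}
Neither $M_0$ nor $M_{p+1}$ consists of two links, since the links form a matching. Let $F$ be the block containing the left end of $M_0$. If the left ends of $M_l$ lie in $F$ and some edge of $M_l$ is not a link, then the left ends of $M_{l+1}$ lie in $F$ by condition 2. So if no pair consisted of two links, all left ends would lie in $F$. The right end of $M_{p+1}$, and hence the whole chain, would then lie in $F$, which is impossible. Let $M_i$ be the first pair consisting of two links. Then $1\le i\le p$, and its left ends lie in $F$.

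Let $j\ge i$ be the first index for which the right ends of $M_j$ share a block. If the right ends of $M_l$ lie in different blocks, then both edges of $M_{l+1}$ are links, again by condition 2. Thus $M_i,\ldots,M_j$ consist of links, and $j\le p$. Finally, replace $i$ by the last index up to $j$ for which the left ends share a block.
\end{proof}

Define $\nu_0(D)=D+1$ and, for $k\ge1$,
\[
\nu_k(0)=1,\qquad\nu_k(D+1)=\nu_k(D)\,\nu_{k-1}(\nu_k(D)).
\]
Each $\nu_k$ is increasing, and $\nu_k(D)\ge D+1$.

\begin{lem}\label{construct}
If $k\ge1$ and $w$ has rank at most $2k-1$, then for each $D\ge0$ there is a $w$-free $D$-regular graph with at most $\nu_k(D)$ vertices.
\end{lem}
\begin{proof}
We use induction on $k$, and then on $D$. A single vertex works for $D=0$. Let $B$ be the graph for $D$, and let $N$ be its number of vertices. Let $\eta$ be the sign opposite to the first letter of $w$, and let $\eta'$ be opposite to the last letter. If $w$ is empty, choose both arbitrarily. We pick an $N$-regular ordered graph $T$ with at most $\nu_{k-1}(N)$ vertices as follows.

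\medskip\noindent
{\bf Case 1: there are no indices $i<j$ with $w_i=\eta$ and $w_j=\eta'$}

Let $T$ be the complete graph on $N+1$ vertices.

\medskip\noindent
{\bf Case 2: there are such indices}

Take the smallest such $i$ and the largest such $j$, and put $w'=w_{i+1}\cdots w_{j-1}$. Each of $w_1\cdots w_i$ and $w_j\cdots w_q$ contains both letters. Hence $k\ge2$, and $w'$ has rank at most $2k-3$. By induction we may choose $T$ to be $w'$-free.

\medskip

Replace each vertex of $T$ by a block that induces a copy of $B$. Replace each edge of $T$ by a link between the corresponding blocks, so that every vertex is in exactly one link. Inside each block, arrange the ends of the links so that any two links going to later blocks have sign $\eta$, and any two links coming from earlier blocks have sign $\eta'$. This can be done in each block separately, because the other ends of its links lie in distinct blocks. The new graph is $(D+1)$-regular and has at most $\nu_k(D+1)$ vertices.

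Suppose that it has a $u$-chain for a factor $u$ of $w$, and take $i\le j$ from Lemma \ref{blocks}. Then $u_i=\eta$ and $u_j=\eta'$. Two blocks are joined by at most one link, so $i<j$. This is a contradiction in Case 1. In Case 2, the word $u'=u_{i+1}\cdots u_{j-1}$ is a factor of $w'$. The edges of $T$ corresponding to $M_i,\ldots,M_j$ form a $u'$-chain, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowerbound}]
Suppose that a $D$-regular graph with at most $n$ vertices has no $w$-chain. Place as many copies as possible side by side on $n$ vertices. The result has no $w$-chain by Lemma \ref{blocks}, so Lemma \ref{tomatrix} gives $f(n,P_w,2)\ge Dn/4$. It remains to see how large $D$ can be.

If $r=0$, some sign $\eta$ does not occur in $w$, and we use the doubling construction familiar from \cite{K,P,T}. Start with one vertex. Repeatedly place two copies of the current graph side by side, and join them by a perfect matching in which any two edges have sign $\eta$. By Lemma \ref{blocks}, no $w$-chain appears. This gives $D=\lfloor\log n\rfloor$.

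If $r=1$, we use Lemma \ref{construct} with $k=1$. Since $\nu_1(D+1)+1\le(\nu_1(D)+1)^2$, we have $\nu_1(D)<2^{2^D}$. This gives $D=\lfloor\log\log n\rfloor$.

For $k\ge2$ we claim that $\lb_k(\nu_k(D))=O(D+1)$. We have $\lb_{k-1}(\nu_{k-1}(x))=O(2^x)$, by the last paragraph if $k=2$ and by induction otherwise. Put $x=\nu_k(D)$ and $x'=\nu_k(D+1)\le\nu_{k-1}(x)^2$. By (\ref{lambda}), $\lb_{k-1}(x')=O(2^x)$. Two more applications of $\lb_{k-1}$ give $O(\log x)$, which is at most $x$ for large $D$. Therefore $\lb_k(x')\le\lb_k(x)+3$ for large $D$, which proves the claim. The largest $D$ with $\nu_k(D)\le n$ thus satisfies $D=\Omega(\lb_k(n))$.
\end{proof}

\section{Upper bounds}\label{upper}

We now show that these constructions are optimal up to constant factors.

\begin{theo}\label{upperbound}
Let $w$ have rank $r$. If $r\ge1$, then $f(n,P_w,2)=O(n\log\log n)$. If $k\ge1$ and $r\ge2k-2$, then $f(n,P_w,2)=O(n\lb_k(n))$.
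\end{theo}

We use one outside result, which includes the Marcus--Tardos theorem.

\begin{theo}[Geneson \cite{G}; see also \cite{GT}]\label{double}
If $Q'$ is obtained from a permutation matrix by doubling every row, then $f(n,Q',2)=O(n)$.
\end{theo}

We apply it to a permutation matrix $Q_g$ of side $g^2$ that has a one in each of its $g^2$ consecutive $g\times g$ blocks.

\subsection{Marks and divisions}

From now on a matrix is a finite set of points in the plane, namely its ones. Its rows and columns are the horizontal and vertical lines that meet it. We write $n(X)$ and $m(X)$ for the numbers of rows and columns of $X$.

A \emph{$g$-grid} consists of $g$ disjoint intervals on each axis. Their $g^2$ products are its \emph{boxes}. A subset of the plane is \emph{$g$-thin} if it misses some box of every $g$-grid. Applying a nondecreasing map to each coordinate preserves $g$-thinness, because disjoint intervals have disjoint intervals as preimages.

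In the induction we will attach a head and a tail to a copy of a shorter chain matrix, so we need to control how far up and to the right that copy extends. A \emph{marked matrix} has a \emph{top mark} on each column, weakly above all ones of that column, and a \emph{right mark} on each row, weakly to the right of all ones of that row. Marks are points of the plane and need not be ones. A copy of $P_w$ is \emph{clear} if
\begin{itemize}
\item $z_0$ is strictly below the top mark of the column of $M_0$, and
\item $z_q$ is strictly to the left of the right mark of the row of $M_{q+1}$.
\end{itemize}
A copy of a head is clear if it satisfies the first condition, and a copy of a tail is clear if it satisfies the second.

A marked matrix is \emph{$(w,g)$-admissible} if it has no clear copy of $P_w$, its set of top marks is $g$-thin, and its set of right marks is $g$-thin. Deleting ones preserves admissibility. A matrix that avoids $P_w$ becomes $(w,2)$-admissible when we put all top marks on one horizontal line and all right marks on one vertical line. We prove Theorem \ref{upperbound} for all admissible matrices.

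Throughout this section, $A$ is $(w,g)$-admissible and $q$ is the length of $w$. All constants depend only on $w$ and $g$. A region of the plane is \emph{mixed} if it contains both a vertical pair and a horizontal pair of $A$.

\begin{lem}\label{nogrid}
There is a constant $G$ such that every $G$-grid has a box that is not mixed.
\end{lem}
\begin{proof}
A $g$-thin set meets $O(h)$ boxes of an $h$-grid, since the $h\times h$ matrix recording these boxes avoids $Q_g$. Fix $h$ so large that every $h$-grid has a box with no mark, and let $G=(3q+3)h$.

Suppose that all boxes of some $G$-grid are mixed. Grouping its intervals, we find a rectangle that has no mark and contains a $(3q+3)$-grid of mixed boxes. This rectangle contains a copy of $P_w$. The top mark of the column of $M_0$ lies above the rectangle, and the right mark of the row of $M_{q+1}$ lies to its right. So the copy is clear, a contradiction.
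\end{proof}

A \emph{division} cuts a rectangle containing $A$ in its interior by horizontal and vertical lines that miss $A$. This produces \emph{row strips}, \emph{column strips} and \emph{cells}. The \emph{size} of the division is the larger of its two numbers of strips. A \emph{run} is a union of consecutive cells of one strip. The \emph{load} of a strip is the largest number of disjoint mixed runs in it, and the load of a division is the largest load of a strip.

A division is \emph{sparse} if no cell contains a vertical or a horizontal pair. Sparse divisions have load zero. The \emph{finest} division, with one row or column in each strip, is sparse.

\begin{lem}\label{merge}
There is a constant $L\ge1$ with the following property. Let $N\ge2$ be an integer. In a division of size at most $N$ and load at most $L$, we can merge disjoint pairs of adjacent column strips so that at most $3N/4$ column strips remain and the load is still at most $L$. The same holds for row strips.
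\end{lem}
\begin{proof}
We first show that in any division of size at most $N$, the loads of the column strips sum to at most $cN$ for a constant integer $c\ge1$. In each column strip choose a largest family of disjoint mixed runs. Record the top cell of each run as a one in a matrix of side $N$. Suppose that this matrix contains $Q_G$ with every row doubled. Each vertical pair of the copy gives a mixed run that starts at its upper one and ends above its lower one. These runs make all boxes of a $G$-grid mixed, contrary to Lemma \ref{nogrid}. The claim now follows from Theorem \ref{double}.

Let $L=12c$, and pair up the column strips in order. Apply the claim to the division in which all pairs are merged. At most $N/12$ pairs have a union of load greater than $L$, and we merge only the others. At most $\lceil N/2\rceil+N/12\le3N/4$ strips remain. The loads of the row strips do not increase, since each new run was already a run. The statement for row strips is symmetric.
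\end{proof}

\begin{lem}\label{sparsify}
In a division of load at most $L$, each column has at most $2L+1$ ones in cells that contain a horizontal pair but are not mixed. Each row has at most $2L+1$ ones in cells that contain a vertical pair but are not mixed.
\end{lem}
\begin{proof}
A cell of the first kind contains at most a single one of the column. If there were $2L+2$ such ones, then taking them two at a time would give $L+1$ disjoint mixed runs. The statement for rows is symmetric.
\end{proof}

\subsection{Levels}

If $A$ lacks either vertical pairs or horizontal pairs, then $|A|\le n(A)+m(A)$. This is enough for all our purposes, so whenever we use levels we assume that $A$ has pairs of both kinds.

A \emph{tower of height $R$} over a sparse division $\mathcal D_0$ is a sequence $\mathcal D_0,\ldots,\mathcal D_R$ of successively coarser divisions of load at most $L$, where $\mathcal D_R$ has a single cell. The \emph{level} of a cell of $\mathcal D_0$, and of the ones in it, is the largest $j$ such that the cell of $\mathcal D_j$ containing it is not mixed. Levels lie between $0$ and $R-1$.

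For $X\subseteq A$, let $X_j$ be the set of its ones of level $j$, and put
\[
\row(X)=\sum_j n(X_j),\qquad \col(X)=\sum_j m(X_j).
\]
Let $\rho$ be a function. We say that $(w,g)$ has \emph{depth $\rho$} if, for every $(w,g)$-admissible $A$ and every $b\ge4$, each sparse division of size at most $b$ has a tower of height $R=O(\rho(b))$ for which
\begin{equation}\label{depth}
|A|=O\bigl(\row(A)+\col(A)+bR\bigr).
\end{equation}
Applying this to the finest division, we see that depth $\rho$ implies
\begin{equation}\label{square}
|A|=O(N\rho(N))\qquad\text{whenever } N\ge\max(n(A),m(A),4).
\end{equation}

\begin{lem}\label{levels}
Every $(w,g)$ has depth $\lb_1$. Suppose further that, for some constant $C$, every $(w,g)$-admissible matrix with a sparse division of size at most $b$, where $b\ge2$, satisfies
\begin{equation}\label{hyp}
|A|=O\bigl(n(A)+m(A)+b\,\psi(b)^C\bigr).
\end{equation}
If $\psi(b)=b$, then $(w,g)$ has depth $\log\log$. If $\psi=\lb_k$, then $(w,g)$ has depth $\lb_{k+1}$.
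\end{lem}
\begin{proof}
Start from a sparse division $\mathcal E_0$ of size at most $b$. Obtain $\mathcal E_{t+1}$ from $\mathcal E_t$ by applying Lemma \ref{merge} once in each direction. Then $\mathcal E_t$ has size at most $(3/4)^tb$, and we reach a single cell at some time $\tau=O(\log b)$. We will choose times $0=t_0<\cdots<t_R=\tau$ and set $\mathcal D_j=\mathcal E_{t_j}$.

The ones of $A_j$ lie in cells of $\mathcal D_j$ that are not mixed. By Lemma \ref{sparsify}, after deleting $O(n(A_j)+m(A_j))$ of them, $\mathcal D_j$ is a sparse division of the rest. The remaining ones lie in mixed cells $Z$ of $\mathcal D_{j+1}$. The restriction of $\mathcal D_j$ to $Z$ has size $b_Z\le2^{t_{j+1}-t_j}$. Each row, each column and each strip of $\mathcal D_j$ meets at most $L$ of the cells $Z$. In particular, $\sum_Z b_Z\le2L(3/4)^{t_j}b$.

If we take $t_j=j$, then each row has at most two remaining ones in each $Z$. Summing over $j$ gives (\ref{depth}), so $(w,g)$ has depth $\lb_1$.

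Now assume (\ref{hyp}), with $C$ a positive integer. Applying it inside each $Z$ gives
\[
|A_j|=O\Bigl(n(A_j)+m(A_j)+b\,(3/4)^{t_j}\,\psi\bigl(2^{t_{j+1}-t_j}\bigr)^C\Bigr).
\]
We choose the times backwards from $\tau$, giving each $t\ge1$ a predecessor $t^-$ with $0\le t^-<t$. To obtain (\ref{depth}) it suffices that
\begin{equation}\label{pred}
\psi\bigl(2^{t-t^-}\bigr)^C=O\bigl((4/3)^{t^-}\bigr).
\end{equation}
In both cases we use the inequality $(4/3)^3>2$.

\medskip\noindent
{\bf Case 1: $\psi(b)=b$}

Let $t^-=t-\lceil t/(4C)\rceil$. The left side of (\ref{pred}) is at most $2^{C+t/4}$, and $t^-\ge3t/4-1$, so (\ref{pred}) holds. The times decrease geometrically, so $R=O(\log\log b)$.

\medskip\noindent
{\bf Case 2: $\psi=\lb_k$}

Let $t^-=\min(t-1,\,3C\lb_k(t))$. If $t^-=t-1$, the left side of (\ref{pred}) is $1$. Otherwise, by (\ref{lambda}), it is at most $2^{C\lb_k(t)}\le(4/3)^{t^-}$. For all large $t$ we have $(t^-)^-\le3C\lb_1(3C\lb_k(t))\le\lb_k(t)$. Hence $R\le2\lb_{k+1}(\tau)+O(1)=O(\lb_{k+1}(b))$.
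\end{proof}

\subsection{Bundles and contraction}

Fix a sparse division $\mathcal D_0$ of size at most $b$, and let $K=3q+1$.

\begin{lem}\label{bundles}
Suppose that each column strip of $\mathcal D_0$ is split into at most $\ell$ runs, called zones. Let $X\subseteq A$ have no vertical pair inside a zone, and put $\beta=Kb\ell^{K+1}$. Then all but at most $Km(A)+2\beta$ ones of $X$ can be partitioned into at most $\beta$ sets, called column bundles. Each bundle $B$ lies in one zone and has a closed interval $I_B$ of horizontal coordinates, inside its strip, with the following properties.
\begin{enumerate}
\item The columns of $B$ lie in $I_B$, strictly to the left of its right endpoint. Bundles in the same zone have disjoint intervals.
\item For each $1\le i\le q$, the strip contains a clear copy of the $i$-head above the zone of $B$. In this copy, $z_{i-1}$ lies in the column at the right endpoint of $I_B$, and all other ones lie to the left of $I_B$.
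\end{enumerate}
\end{lem}
\begin{proof}
Discard the top $K$ ones of $X$ in each column, or all of them if there are fewer. If a column still has ones, its \emph{type} is the list of the $K$ distinct zones containing its discarded ones. Each strip has at most $\ell^K$ types. Call the $K$ leftmost columns of each type \emph{special}, or all columns of that type if there are fewer. Discard the remaining ones in special columns. There are at most $\beta$ of these.

In each zone, the special columns separate the surviving ones into groups. Every nonempty group has a special column on its left, so there are at most $\beta$ such groups in all. For each group, let $I_B$ be the interval spanned by its columns. Discard its rightmost one, and let $B$ be the rest. Property 1 holds because the ones of a group lie in distinct columns.

Let $c$ be the column at the right endpoint of $I_B$. It is not special, so $K$ special columns of the same type lie to the left of $I_B$. These columns and $c$ all have ones in the same $K$ zones, and those zones lie above the zone of $B$.

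The $i$-head has $3i\le K-1$ ones, no two in a row, and $z_{i-1}$ is alone in its last column. Map this column to $c$, and map its other columns in order to the special columns. Take its $s$th one from the top in the $(s+1)$st of the $K$ zones. This gives the required copy. It is clear, because the column of $M_0$ also has a one in the first zone, which is above $z_0$.
\end{proof}

Symmetrically, a splitting of the row strips into zones gives \emph{row bundles}. A row bundle $B'$ has an interval $J_{B'}$ of vertical coordinates, and its ones lie strictly below the top endpoint of $J_{B'}$. For each $j$, its strip contains a clear $j$-tail to the right of its zone. In this tail, $z_j$ lies at the top endpoint of $J_{B'}$ and all other ones lie below $J_{B'}$.

\begin{lem}\label{meet}
If $w$ has rank at least $1$, then $|B\cap B'|\le1$ for every column bundle $B$ and row bundle $B'$.
\end{lem}
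\begin{proof}
Two common ones would lie in one cell of $\mathcal D_0$, so they would have a sign. Choose $i$ such that $w_i$ is this sign, and use the two ones as $M_i$. Add the $i$-head of $B$ and the $i$-tail of $B'$. The head lies in the column strip of the cell, above the cell. The tail lies in the row strip of the cell, to its right. Together with the positions of $z_{i-1}$ and $z_i$, this gives the orders (\ref{roworder}) and (\ref{colorder}). We obtain a clear copy of $P_w$, a contradiction.
\end{proof}

Now fix a tower of height $R$ over $\mathcal D_0$. The \emph{level zones} of a strip of $\mathcal D_0$ are its maximal runs of cells of equal level. Their top edges will supply the top marks of a contracted matrix.

\begin{lem}\label{classes}
For each $j$, the zones of level $j$ in the column strips can be split into $2L$ classes, each with at most one zone in each strip. The union of the top edges of the zones in a class is $g'$-thin, where $g'=\max(3G,L+1)$. The symmetric statement holds for row strips and right edges.
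\end{lem}
\begin{proof}
We regard edges as open segments. Consider the cell just above a zone of level $j$. If that cell has smaller level, then the top edge of the zone lies on the bottom edge of a mixed cell of $\mathcal D_j$. If it has larger level or does not exist, then the top edge of the zone lies on the top edge of a mixed cell of $\mathcal D_{j+1}$. Classify the zone by which case occurs, and by the position of that mixed cell among the at most $L$ mixed cells of its column strip.

It remains to show that, in a division of load at most $L$, the union of the top edges of the mixed cells is $g'$-thin. The proof for bottom edges is the same. Suppose that this union meets all boxes $Y_a\times X_c$ of a $g'$-grid, where the $Y_a$ are the vertical intervals and the $X_c$ are the horizontal intervals, both in order. For $1<a,c<g'$, take a mixed cell $Z$ whose top edge meets $Y_a\times X_c$.

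Each of $Y_{a-1}$ and $Y_{a+1}$ contains the height of a horizontal line of the division, and $Z$ crosses no such line. The column strip of $Z$ contains neither $X_{c-1}$ nor $X_{c+1}$, since otherwise it would have $g'>L$ mixed cells. So $Z$ lies in the rectangle spanned by the $3\times3$ boxes centered at $Y_a\times X_c$. Grouping the intervals in threes now gives a $G$-grid of mixed boxes, contrary to Lemma \ref{nogrid}.
\end{proof}

For level zones we can therefore take $\ell=2LR$ in Lemma \ref{bundles}, which gives $\beta=O(bR^{K+1})$. In the next lemma all bundles come from level zones. A \emph{contraction of rank $r$} means a $(w',\max(g,g'))$-admissible matrix, where $w'$ is a factor of $w$ of rank at least $r$.

\begin{lem}\label{contract}
Let $Y\subseteq A$ be covered by the column bundles in the zones of one class, and let $r\ge0$.
\begin{enumerate}
\item[(a)] If $w$ has rank at least $r+1$, then there is a contraction $A'$ of rank $r$ with $n(A')\le n(Y)$, $m(A')\le\beta$ and $|Y|\le2|A'|+\beta$.
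\item[(b)] If $w$ has rank at least $r+2$ and $Y$ is also covered by the row bundles in the zones of one class, then there is a contraction $A'$ of rank $r$ with $n(A'),m(A')\le\beta$ and $|Y|\le4|A'|+2\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
We prove (b) first. Any two ones in a bundle lie in different rows and different columns. For $p\in Y$, let $p^{\downarrow}$ be the next one of $Y$ below $p$ in its column bundle. Let $p^{\leftarrow}$ be the next one of $Y$ to the left of $p$ in its row bundle. Both exist for all but at most $2\beta$ ones. Choose signs $\eta,\eta'$ and a set $Y'\subseteq Y$ with $|Y'|\ge(|Y|-2\beta)/4$ such that, for every $p\in Y'$, the pair $\{p,p^{\downarrow}\}$ has sign $\eta$ and the pair $\{p,p^{\leftarrow}\}$ has sign $\eta'$.

Let $i$ be the first position of $\eta$ in $w$, and let $j$ be the last position of $\eta'$. Take $r+2$ disjoint factors $+-$ or $-+$ of $w$. Position $i$ is no later than the end of the first, and position $j$ is no earlier than the start of the last. So $i<j$, and $w'=w_{i+1}\cdots w_{j-1}$ has rank at least $r$.

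The intervals $I_B$ from one class are disjoint, and so are the intervals $J_{B'}$. Let $\Phi$ act on each axis by collapsing each of these intervals to a point, while keeping all other points distinct and in order. By Lemma \ref{meet}, $\Phi$ is injective on $Y$. Put $A'=\Phi(Y')$.

As the top mark of the column coming from $B$, take the image of a point on the top edge of the zone of $B$ with horizontal coordinate in $I_B$. Define the right marks symmetrically. Both sets of marks are $g'$-thin by Lemma \ref{classes}.

Suppose that $A'$ has a clear copy of $P_{w'}$, and pull it back to $Y'$. All strict inequalities between coordinates are preserved. The vertical pair becomes two ones in a column bundle $B$. Keep the upper one $p$, and replace the lower one by $p^{\downarrow}$. The new one has its column in $I_B$ and its row weakly between the two old rows, so its position relative to the rest of the copy is unchanged. In the same way, the horizontal pair becomes two ones in a row bundle $B'$. Keep the right one $s$, and replace the left one by $s^{\leftarrow}$.

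We now have a copy of the part $z_i,M_i,\ldots,z_{j-1},M_{j-1},M_j$ of $P_w$, with $M_i\subseteq B$ and $M_j\subseteq B'$. All its ones outside $M_i$ lie to the right of $I_B$, and all its ones outside $M_j$ lie above $J_{B'}$. Since the copy in $A'$ was clear, this part lies below the top edge of the zone of $B$ and to the left of the right edge of the zone of $B'$.

Add the $i$-head of $B$ and the $j$-tail of $B'$. The head lies above the middle part, with $z_{i-1}$ between the columns of $M_i$ and $M_{i+1}$ and its other ones to the left of $M_i$. The tail lies to the right of the middle part, with $z_j$ between the rows of $M_{j-1}$ and $M_j$ and its other ones below $M_j$. This is a clear copy of $P_w$ in $A$, a contradiction. Hence $A'$ is admissible.

For (a), choose only $\eta$, so that $|Y'|\ge(|Y|-\beta)/2$. The word $w'=w_{i+1}\cdots w_q$ has rank at least $r$. Let $\Phi$ collapse only the intervals $I_B$. It is injective on $Y$ because $\mathcal D_0$ is sparse. Define the top marks as before, and let the right marks be the images of the right marks of $A$, which form a $g$-thin set. A clear copy of $P_{w'}$ now pulls back with its horizontal pair intact, and with $z_q$ to the left of the right mark of that pair's row. Replacing the vertical pair as above and adding the $i$-head gives a clear copy of $P_w$ in $A$, which is again a contradiction.
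\end{proof}

We can now carry out the induction.

\begin{proof}[Proof of Theorem \ref{upperbound}]
Suppose first that $w$ has rank at least $1$, and let $A$ have a sparse division of size at most $b$. Apply Lemma \ref{bundles} in both directions, with $X=A$ and with single cells as zones. Then $\beta=Kb^{K+2}$, and Lemma \ref{meet} gives
\[
|A|\le K(n(A)+m(A))+4\beta+\beta^2.
\]
By Lemma \ref{levels}, $(w,g)$ has depth $\log\log$. The first assertion now follows from (\ref{square}).

For the second assertion, by (\ref{square}) it suffices to prove the following statement for each $k\ge1$:
\begin{equation}\label{induction}
\text{if $w$ has rank at least $2k-2$, then $(w,g)$ has depth $\lb_k$ for every $g$.}
\end{equation}
Lemma \ref{levels} gives the case $k=1$. Assume (\ref{induction}) for some $k$. We write $\widetilde O(b)$ for $O(b\lb_k(b)^C)$ with some constant $C$, and we may assume $b\ge4$. By (\ref{lambda}), if $b'=\widetilde O(b)$, then any quantity that is $\widetilde O(b')$ is also $\widetilde O(b)$. The towers below have height $R=O(\lb_k(b))$, so there are $O(\lb_k(b))$ classes and $\beta=\widetilde O(b)$. By (\ref{induction}) and (\ref{square}), a contraction of rank $2k-2$ with $\widetilde O(b)$ rows and columns has $\widetilde O(b)$ ones.

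\medskip\noindent
{\bf Step 1: if $w$ has rank at least $2k-1$ and $m(A)\le b$, then $|A|=O(n(A))+\widetilde O(b)$}

Start from the finest division, and apply Lemma \ref{merge} to the row strips until at most $b$ remain. Each column strip still holds a single column, so no cell contains a horizontal pair. By Lemma \ref{sparsify}, deleting $O(n(A))$ ones makes the division sparse. Replace $A$ by what remains, and take a tower satisfying (\ref{depth}). Since $\col(A)\le bR$, it remains to bound $\row(A)$.

Form $X$ by choosing, for each $j$, a single one from each row of $A_j$. Then $|X|=\row(A)$, and $X$ has no horizontal pair inside a level zone. By Lemma \ref{bundles}, all but $O(n(A))+\widetilde O(b)$ ones of $X$ lie in row bundles. For each class, the symmetric form of Lemma \ref{contract}(a) gives a contraction of rank $2k-2$ with at most $\beta$ rows and $b$ columns. So the bundles of each class have $\widetilde O(b)$ ones. Summing over the classes completes Step 1.

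\medskip\noindent
{\bf Step 2: if $w$ has rank at least $2k$, then (\ref{hyp}) holds with $\psi=\lb_k$}

Let $A$ have a sparse division of size at most $b$, and take a tower satisfying (\ref{depth}). By symmetry, it suffices to bound $\col(A)$.

Form $X$ by choosing, for each $j$, a single one from each column of $A_j$, so that $|X|=\col(A)$. All but $O(m(A))+\widetilde O(b)$ ones of $X$ lie in column bundles. Let $Y$ be the union of the bundles in a class of level $j$. Lemma \ref{contract}(a) gives a contraction of rank $2k-1$ with at most $n(X_j)$ rows and $\beta$ columns. By Step 1, $|Y|=O(n(X_j))+\widetilde O(b)$. There are only $2L$ classes of each level, so
\begin{equation}\label{first}
\col(A)=O\bigl(m(A)+\row(X)\bigr)+\widetilde O(b).
\end{equation}

Next form $X'\subseteq X$ by choosing, for each $j$, a single one from each row of $X_j$. Then $|X'|=\row(X)$, and two ones of $X'$ of equal level share neither a row nor a column. Apply Lemma \ref{bundles} to $X'$ in both directions. All but $O(n(A)+m(A))+\widetilde O(b)$ ones of $X'$ lie in both a column bundle and a row bundle. Split these ones by the classes of their two bundles. For each of the $O(R^2)$ parts, Lemma \ref{contract}(b) gives a contraction of rank $2k-2$ with at most $\beta$ rows and columns. So each part has $\widetilde O(b)$ ones, and
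\begin{equation}\label{second}
\row(X)=O\bigl(n(A)+m(A)\bigr)+\widetilde O(b).
\end{equation}
Combining (\ref{depth}), (\ref{first}) and (\ref{second}) completes Step 2.

\medskip

By Step 2 and Lemma \ref{levels}, $(w,g)$ has depth $\lb_{k+1}$ whenever $w$ has rank at least $2k$. This is (\ref{induction}) for $k+1$. The induction is complete, and Theorems \ref{upperbound} and \ref{main} follow.
\end{proof}

\section{Conclusions and future directions}\label{conclusion}

We determined the order of the extremal function of every chain matrix. As a result, a single pattern can have extremal function $\Theta(n\log\log n)$, as asked by Pettie and Tardos, or $\Theta(n\lb_k(n))$ for any $k$. In particular, there is no $k$ for which the bound $f(n,P,2)=O(n\lb_k(n))$ forces $P$ to be quasilinear.

A natural next step is to classify all patterns obtained from a permutation matrix by repeating some entries horizontally and others vertically. Lemmas \ref{nogrid} and \ref{merge} extend to these patterns, but the contraction argument uses the particular shape of $P_w$. We also do not know whether a single pattern can have an intermediate order such as $n\log\log\log n$.

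Our results do not touch the gap between $n$ and $n\alpha(n)$, about which Pettie and Tardos also asked \cite{PT2}. In higher dimensions, all our examples are derived from two-dimensional ones. It would be interesting to know whether $f(n,P,d)/n^{d-1}$ can have an order below $\log n$ that does not occur for $d=2$.

\end{document}
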